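\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{corollary*}{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\alg}{\mathrm{alg}}

\title{Domination, products and Zariski dense orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

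\begin{document}

\begin{abstract}
The Zariski dense orbit conjecture predicts that a dominant rational self-map without invariant functions has a dense orbit, even over the algebraic numbers. We prove that the conjecture is preserved when a system of any dimension is multiplied by arbitrary dominant rational self-maps of surfaces. We also prove it for all towers of curve fibrations over products of surfaces, and in particular for all triangular maps. The proof follows an analysis of the system by fibrations, using canonical bases, weight and disintegration.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero. A \emph{system} $(X,f)$ is an irreducible $k$-variety with a dominant rational self-map, and an \emph{invariant function} is a nonconstant $\psi \in k(X)$ with $\psi \circ f = \psi$. Orbits are forward orbits avoiding the indeterminacy locus, and a dense orbit is a Zariski dense one. A system with an invariant function has no dense orbit. The Zariski dense orbit conjecture (see \cite{Zh}, \cite{ABR} and \cite[Conjecture 7.14]{MS}) asserts that every other system has a $k$-point with dense orbit.

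The conjecture is true when $k$ is uncountable \cite{AC,BGR}, and open over $\Qbar$. Medvedev and Scanlon proved it for products of one-variable polynomials \cite{MS}. Xie proved it for birational maps of surfaces \cite{X15}, and for endomorphisms of smooth projective surfaces and of $(\mathbb{P}^1)^n$ \cite{X}. It holds for endomorphisms of semiabelian varieties \cite{GSc,GSa}, and passes to skew products with linear fibers \cite{GX}. Following Matsuzawa and Wang \cite{MW}, Matsuzawa and Xie \cite{MX} used heights to prove it for birational maps over $\Qbar$ whose dynamical degrees satisfy $\lambda_3 < \lambda_1$.

One may ask whether the conjecture passes to products. To see the difficulty, let $f$ be an automorphism of positive entropy of a projective K3 surface. For $f \times f$ we have $\lambda_3 = \lambda_1$, so \cite{MX} does not apply. The multipliers at each periodic point are multiplicatively dependent, so neither does the local criterion of \cite{ABR}. Moreover, the graphs of the iterates of $f$ form a Zariski dense family of invariant surfaces. We answer the question when all factors but one have dimension at most two.

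\begin{introthm}\label{A}
Let $(S_1,f_1), \dots, (S_r,f_r)$ be systems of dimension at most two. Let $(Y,g)$ be any system, and let $y \in Y(k)$ have a dense orbit. If $f_1 \times \cdots \times f_r \times g$ has no invariant function, then there are $x_i \in S_i(k)$ such that $(x_1, \dots, x_r, y)$ has a dense orbit.
\end{introthm}

This is a special case of a result about fibrations. A \emph{map of systems} is an equivariant dominant rational map, and $\deg f = [k(X) : f^*k(X)]$. An \emph{analysis} of $X$ is a sequence of maps of systems
\[ X = X_r \dashrightarrow X_{r-1} \dashrightarrow \cdots \dashrightarrow X_0 = \text{point}. \]
Writing $f_i$ for the self-map of $X_i$, we call the analysis \emph{admissible} if each step satisfies one of the following:
\begin{enumerate}[(a)]
\item $\dim X_i - \dim X_{i-1} \leq 1$,
\item $\dim X_i - \dim X_{i-1} = 2$ and $\deg f_i > \deg f_{i-1}$,
\item the step is the projection $S \times X_{i-1} \to X_{i-1}$, for a system $S$ of dimension two.
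\end{enumerate}
Our main result, proved as Theorem \ref{main}, is:

\begin{introthm}\label{B}
Let $(X,f)$ have an admissible analysis. Let $(Y,g)$ be any system, and let $y \in Y(k)$ have a dense orbit. If $f \times g$ has no invariant function, then $(x,y)$ has a dense orbit for some $x \in X(k)$.
\end{introthm}

\begin{corollary*}
The Zariski dense orbit conjecture holds for:
\begin{enumerate}
\item all products of dominant rational self-maps of curves and surfaces,
\item all dominant rational maps of $\mathbb{A}^n$ of the triangular form
\[(x_1, \dots, x_n) \mapsto (h_1(x_1), h_2(x_1,x_2), \dots, h_n(x_1, \dots, x_n)),\]
\item all dominant rational self-maps of threefolds preserving a fibration by curves,
\item the map induced on $\operatorname{Hilb}^n(S)$ by any dominant rational self-map of a smooth surface $S$.
\end{enumerate}
\end{corollary*}

The plan of the proof comes from work of Eagles and Jimenez \cite{EJ} on finite rank stable theories. They follow an analysis of a type one fibration at a time, asking whether the type is dominated by its image or whether the fibers add a Morley power to its domination decomposition. They use a canonical base to turn a failure of domination into a new definable map, and they treat disintegrated fibers separately.

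Their theorems do not apply here, since the theory of generic difference fields is unstable and $k$-points are not generic. The plan does survive, if we read ``$x$ is independent of $y$'' as ``$(x,y)$ has a dense orbit''. At some steps the base dominates: once a point of the base is independent of $y$, so is almost every suitable point above it. At the other steps we find $n$ points in one fiber whose joint orbit is dense in the $n$-th fiber power. Since $y$ has weight at most $\dim Y$, one of them is independent of $y$ when $n$ is large. A canonical base argument refines the analysis until only these two behaviors occur.

It remains to find dense orbits in fiber powers. When the maps on the fibers are not invertible, we combine $p$-adic recurrence with Hilbert's irreducibility theorem to show that orbit closures have maximal degree. This says nothing about birational maps. For those we prove, in Theorem \ref{disint}, that a birational surface map with $\lambda_1 > 1$ is disintegrated unless it is covered by an automorphism of a torus or an abelian surface. The use of disintegration to produce dense orbits is due to Medvedev and Scanlon \cite{MS}, for one-variable polynomials.

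We do not prove the full conjecture. In particular, our method does not handle general non-split families of birational surface maps.

Section \ref{sec:prel} collects the facts we need. In Section \ref{sec:fib} we refine the analysis and treat every kind of step but one. Section \ref{sec:disint} treats the remaining kind, and Section \ref{sec:main} assembles the proof.

\section{Preliminaries}\label{sec:prel}

The existence of an invariant function is unaffected by passing to an iterate (take symmetric functions) or by extending $k$ (use the Nullstellensatz). An orbit is dense for $f$ if and only if it is dense for an iterate. The data in Theorem \ref{B} are defined over a finitely generated field, so \emph{we assume from now on that $k$ is the algebraic closure of a finitely generated field}.

A \emph{fibration} $X \dashrightarrow B$ is a dominant rational map with geometrically irreducible generic fiber. For a fibration of systems, we write $f_B$ for the self-map of $B$ and call $\deg f / \deg f_B$ the \emph{relative degree}. We write $X^{(n)}$ for the $n$-th fiber power of $X$ over $B$, with $X^{(0)} = B$. It is again a system, and plays the role of a Morley power of the fiber. Note that two systems related by a generically finite map have the same degree.

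\begin{lemma}\label{limit}
The Zariski closures of the tails of an orbit are eventually equal to one closed set $W$, which we call its \emph{limit set}. The map $f$ permutes the components of $W$ cyclically, sending each dominantly to the next. If a morphism of systems $X \to B$ sends the orbit to a dense one, then every component of $W$ dominates $B$.
\end{lemma}

\begin{proof}
The closures decrease, so they stabilize. Each component of $W$ contains a dense set of points of the orbit, so $f$ is generically defined on it, and the closures of the images of the components cover $W$. Hence $f$ permutes the components. The union of the components in one cycle contains a tail of the orbit, so it is $W$. Finally, some component dominates $B$, and this property passes to the next component.
\end{proof}

A closed subset of pure codimension one is \emph{totally invariant} if it is the union of the prime divisors that $f$ maps dominantly to its components. The next fact is due to Cantat \cite{C10}; see also \cite[Corollary 1.3]{BMT}.

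\begin{fact}\label{hyp}
A system without invariant functions has only finitely many totally invariant hypersurfaces.
\end{fact}

\begin{lemma}\label{total}
Let $Z_i$, for $i \in \mathbb{Z}/m\mathbb{Z}$, be prime divisors meeting the smooth locus of $X$, such that $f$ maps $Z_i$ dominantly to $Z_{i+1}$ with degree $d_i$. If $\prod d_i \geq (\deg f)^m$, then $\bigcup Z_i$ is totally invariant.
\end{lemma}

\begin{proof}
By the fundamental inequality for extensions of a discrete valuation, the degrees of the prime divisors mapping dominantly to $Z_{i+1}$ add up to at most $\deg f$. So $d_i = \deg f$ for all $i$, and $Z_i$ is the only such divisor.
\end{proof}

\begin{fact}[\cite{AC}, {\cite[Theorem 1.2]{BGR}}]\label{uncountable}
Over an uncountable algebraically closed field, a system without invariant functions has a dense orbit.
\end{fact}

We now recall the $p$-adic method. Suppose that $X$ is smooth, and fix a dense Zariski open $X^\circ \subset X$ on which $f$ is an \'etale morphism to $X$. Open subsets of $X(\Cp)$ are always meant in the $p$-adic topology.

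\begin{definition}
Given an embedding $k \subset \Cp$, a point $x \in X(\Cp)$ is \emph{interpolable} if there is a rigid analytic map $\Phi_x$ from the closed unit disc to $X^\circ$ with $\Phi_x(n) = f^n(x)$ for all $n \in \mathbb{N}$.
\end{definition}

The following combines work of Amerik \cite{Am} and Poonen \cite{Po}. For finitely generated fields, see the proofs of \cite[Propositions 3.24 and 3.27]{X}.

\begin{fact}\label{padic}
There are a prime $p$, an embedding $k \subset \Cp$ and $m \geq 1$ with the following property. After replacing $f$ by $f^m$, and $X^\circ$ by $\{x : x, f(x), \dots, f^{m-1}(x) \in X^\circ\}$, some nonempty open subset of $X(\Cp)$ consists of interpolable points.
\end{fact}

\begin{lemma}\label{interp}
Let $x \in X(k)$ be interpolable, with orbit closure $Z$.
\begin{enumerate}
\item For every infinite $I \subset \mathbb{N}$, the set $\{f^n(x) : n \in I\}$ is Zariski dense in $Z$.
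\item $Z$ is irreducible, contains the image of $\Phi_x$, and is mapped dominantly to itself.
\item $f(\Phi_x(t)) = \Phi_x(t+1)$ for all $t \in \Zp$.
\item If $x'$ is interpolable and $f^n(x') = f^n(x)$ for some $n$, then $x' = x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage under $\Phi_x$ of a Zariski closed set is finite or the whole disc. This gives (1) and (2). Statements (3) and (4) hold by continuity, as every tail of $\mathbb{N}$ is dense in $\Zp$.
\end{proof}

We will choose our points using Hilbert's irreducibility theorem. Let $K \subset k$ be finitely generated with $K^{\alg} = k$, and let $V$ be a geometrically irreducible $K$-variety.

\begin{definition}
Let $V' \to V_1$ be a finite \'etale cover of a dense open $V_1 \subset V$, all over $K$, with $V'$ irreducible over $K$. The associated \emph{Hilbert subset} of $V$ is the set of $x \in V_1(k)$ such that the points of $V'(k)$ above $x$ are all conjugate over $K(x)$.
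\end{definition}

Part (3) of the next lemma is a variant of an argument of Xie; see the proof of \cite[Proposition 3.9]{X}.

\begin{lemma}\label{hilbert}
\begin{enumerate}
\item A finite intersection of Hilbert subsets and dense Zariski open subsets contains a Hilbert subset. So does the preimage of a Hilbert subset under a fibration defined over $K$.
\item Let $V \to B$ be a fibration over $K$, and $H$ a Hilbert subset of $V$. There is a Hilbert subset $H_B$ of $B$ such that, for $b \in H_B$, the fiber $V_b$ is geometrically irreducible and $H \cap V_b$ is a Hilbert subset of $V_b$ over $K(b)$.
\item If $V$ is smooth and $k \subset \Cp$, then every Hilbert subset is dense in $V(\Cp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a compositum of the function fields of the covers, and remove the Galois conjugates of the unwanted closed sets. For preimages, note that an irreducible cover stays irreducible after pullback by a fibration.

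For (2), let $B'$ be a model of the algebraic closure of $K(B)$ in $K(V')$. Over a dense open subset of $B$, the map $B' \to B$ is finite \'etale, and both $V \to B$ and $V' \to B'$ have geometrically irreducible fibers. Let $H_B$ be associated with $B'$. For $b \in H_B$, the fiber $B'_b$ is the spectrum of a field, so $V'_b$ is irreducible over $K(b)$.

For (3), let $U \subset V(\Cp)$ be nonempty and open. Shrinking $V_1$ and $U$, we may assume that $U \subset V_1(\Cp)$ and that there is an \'etale $K$-morphism $t : V_1 \to \mathbb{A}^e$. The open set $t(U)$ contains a point $w \in \Qbar^e$. Compose $t$ with the minimal polynomials of the coordinates of $w$. We obtain a quasi-finite $K$-morphism under which the image of $U$ is a neighborhood of $0$. By Hilbert's irreducibility theorem \cite[Chapter 9]{Lang}, there is $c \in \mathbb{Q}^e$ in this neighborhood such that the points of $V'(k)$ above $c$ are all conjugate over $K$. Any point of $U$ above $c$ lies in the Hilbert subset.
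\end{proof}

We finish with birational maps of surfaces. Let $S$ be a smooth projective surface over an algebraically closed field of characteristic zero, with an ample class $D$. For $h \in \Bir(S)$, put $\deg_D h = D \cdot h^*D$ and $\lambda_1(h) = \lim (\deg_D h^n)^{1/n}$. A subset of $\Bir(S)$ is \emph{bounded} if $\deg_D$ is bounded on it. On $\mathbb{P}^2$ we take $D$ to be a line.

\begin{fact}\label{surf}
\begin{enumerate}
\item \cite{C11} The group $\Bir(S)$ acts by isometries on a real hyperbolic space, with a point $o$ such that $\cosh \operatorname{dist}(o, ho) = \deg_D h / D^2$. The translation length of $h$ is $\log \lambda_1(h)$. If it is positive, then $h$ translates a unique geodesic, its \emph{axis}, and $\deg_D h^n \asymp \lambda_1(h)^{|n|}$.
\item \cite{DF,C11} If $\lambda_1(h) = 1$, then either $(S,h)$ maps to a one-dimensional system, or an iterate of $h$ is conjugate to an element of $\Aut^0(S')$ for a projective surface $S'$. If $\lambda_1(h) > 1$, then $S$ is rational, or birational to an abelian, K3 or Enriques surface.
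\item \cite{BC} If $\lambda_1(h) > 1$, then $\lambda_1(h) > 1.17$. If moreover $S = \mathbb{P}^2$, then $h$ is conjugate to a map $h'$ with $\deg_D h'$ bounded in terms of $\lambda_1(h)$ alone.
\item \cite[Appendix by Cantat]{DP} If $h \in \Bir(\mathbb{P}^2_{\mathbb{C}})$ has $\lambda_1(h) > 1$ and normalizes an infinite bounded subgroup, then $h$ is conjugate to an automorphism of the variety $\Gm^2$.
\item \cite{DN} Two systems related by a generically finite map have the same $\lambda_1$.
\end{enumerate}
\end{fact}

Birational self-maps of minimal abelian, K3 and Enriques surfaces are automorphisms. In the last two cases $\Aut^0$ is trivial, so bounded subgroups are finite. The orders of these finite groups have an absolute bound. Indeed, the automorphism group of a complex K3 surface acts faithfully on $H^2(S,\mathbb{Z}) \cong \mathbb{Z}^{22}$, and an Enriques surface has a canonical K3 double cover.

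\section{Dense orbits and fibrations}\label{sec:fib}

In this section we lift dense orbits through one step of an analysis. We first reduce to a short list of steps.

\subsection{Refining the analysis}

The next lemma adapts the canonical base argument of \cite[Subsection 3.3]{EJ}. Related statements for difference fields appear in \cite{CH} and \cite{BMS}.

\begin{lemma}\label{cb}
Let $X \dashrightarrow B$ be a fibration of systems of relative degree greater than one, where $B$ has no invariant function. If some $X^{(n)}$ has an invariant function, then the fibration is a composition of two fibrations of systems, both of positive relative dimension.
\end{lemma}

\begin{proof}
Take $n \geq 1$ minimal, and let $\psi$ be an invariant function on $X^{(n)}$. Put $F = k(B)$ and $E' = k(X^{(n-1)})$, and let $E$ be the function field of the last factor. Then $k(X^{(n)}) = EE'$. Write $\sigma$ for the pullback endomorphism of this field.

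View $\psi$ as a function on the generic fiber of $X^{(n-1)} \dashrightarrow B$, with coefficients in $E$. Let $E_0$ be the field of definition of its graph over $F$, that is, its canonical base. Thus $E_0$ is the smallest field between $F$ and $E$ with $\psi \in E_0E'$. By minimality of $n$, we have $E_0 \neq F$.

From $\psi = \sigma(\psi) \in \sigma(E_0)E'$ we get $E_0 \subset F\sigma(E_0)$. The fields $F\sigma^j(E_0)$ therefore increase with $j$. Since $E/F$ is finitely generated, they stabilize at a field $E_1$ with $F\sigma(E_1) = E_1$.

As $F$ is algebraically closed in $E$, the extension $E_1/F$ is transcendental. For the same reason, $\sigma(E_1)$ and $F$ are linearly disjoint over $\sigma(F)$, so
\[ [E_1 : \sigma(E_1)] = [F : \sigma(F)] = \deg f_B. \]
If $E/E_1$ were finite, this would give $\deg f = \deg f_B$. So $E/E_1$ is also transcendental. The algebraic closure of $E_1$ in $E$ is stable under $\sigma$, and is the function field of the required intermediate system.
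\end{proof}

\begin{proposition}\label{refine}
Suppose that $(X,f)$ has an admissible analysis and no invariant function. Then some iterate has an analysis in which each step is, birationally, of one of the following kinds:
\begin{enumerate}[(I)]
\item a generically finite map,
\item a fibration of relative dimension one and relative degree one,
\item a projection $G \times B \to B$, where $G$ is a connected commutative algebraic group equipped with a translation,
\item a fibration of relative dimension at most two and relative degree greater than one, none of whose fiber powers has an invariant function,
\item a projection $S \times B \to B$, where $S$ is a surface equipped with a birational map having $\lambda_1 > 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
All five kinds are stable under iteration, and no level of the analysis has an invariant function. By Stein factorization, a step satisfying (a) or (b) is a fibration followed by a step of kind (I). By Lemma \ref{cb}, a fibration of relative dimension one is of kind (II) or (IV). By the same lemma, a fibration satisfying (b) is of kind (IV) or is a composition of two fibrations of relative dimension one.

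Now consider a step satisfying (c). If the self-map of $S$ is not birational, the step satisfies (b). If $S$ maps to a one-dimensional system, the step splits into two satisfying (a). By Fact \ref{surf}(2), the remaining steps are of kind (V), or have an iterate lying in some $\Aut^0(S')$. In the latter case, a further iterate generates a dense subgroup of a connected commutative algebraic group. Since $S$ has no invariant function, this group has an open orbit by Rosenlicht's theorem. The orbit is a quotient group on which the iterate acts by translation, so the step is of kind (III).
\end{proof}

We will see in Section \ref{sec:main} that the following costs no generality. It is in force for the rest of this section and in Proposition \ref{stepV}.

\begin{assumption}\label{setup}
We are given an analysis $X_r \to \cdots \to X_0$ with steps of kinds (I)--(V). The $X_i$ are smooth, and the steps are smooth morphisms sending $X_i^\circ$ into $X_{i-1}^\circ$. For kinds (III) and (V), the variety $X_i$ is open in the corresponding product. All of this is defined over $K$, and an embedding $k \subset \Cp$ is fixed. Finally, $y \in Y(k)$ has a dense orbit, and $X_r \times Y$ has no invariant function.
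\end{assumption}

\begin{definition}
A level $X$ of the analysis is \emph{good} if, for every nonempty open set $U \subset X(\Cp)$ of interpolable points and every Hilbert subset $H$ of $X$, there is $x \in U \cap H$ such that $(x,y)$ has a dense orbit.
\end{definition}

The point $X_0$ is good. For a step $\pi : X \to B$ and $U$ as above, the set $\pi(U)$ is open and consists of interpolable points. Suppose that $\pi$ is a fibration and $B$ is good. Then Lemma \ref{hilbert} gives $b \in \pi(U) \cap B(k)$ such that
\begin{equation}\label{choice}
(b,y) \text{ has a dense orbit, and } H \cap U \cap X_b \text{ is dense in } U \cap X_b. \tag{$*$}
\end{equation}

\subsection{When the base dominates}

\begin{proposition}\label{dominates}
Let $\pi : X \to B$ be a step of kind (I), (II) or (III). If $B$ is good, then so is $X$.
\end{proposition}

\begin{proof}
Fix $U$ and $H$. For kind (I), the cover defining $H$ is also a finite \'etale cover of a dense open subset of $B$. Choose $b \in \pi(U)$ in the associated Hilbert subset, with $(b,y)$ having a dense orbit. Any $x \in U$ above $b$ lies in $H$, and $(x,y)$ has a dense orbit for dimension reasons.

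For the other two kinds, choose $b$ satisfying \eqref{choice}. For a $k$-point $x \in U \cap X_b$, let $W_x$ be the limit set of $(x,y)$. By Lemma \ref{limit}, each of its components dominates $B \times Y$. It suffices to show that $W_x = X \times Y$ for all but finitely many $x$.

Consider kind (II), and suppose $W_x \neq X \times Y$. Its components $Z_i$, for $i \in \mathbb{Z}/m\mathbb{Z}$, are prime divisors, generically finite of some degrees $c_i$ over $B \times Y$. They meet the smooth locus because they dominate $Y$. The degree $d_i$ of $Z_i \dashrightarrow Z_{i+1}$ satisfies
\[ d_i \, c_{i+1} = c_i \deg(f_B \times g) = c_i \deg(f \times g). \]
By Lemma \ref{total}, $W_x$ is totally invariant. By Fact \ref{hyp}, all these $W_x$ lie in a single hypersurface. Over some dense open $O \subset B \times Y$, this hypersurface has at most $c$ points in each fiber, for some $c$.

Suppose that $c+1$ distinct points $x$ have $W_x \neq X \times Y$. Choose a large $n$ with $(f_B^n(b), g^n(y)) \in O$. The $c+1$ points $(f^n(x), g^n(y))$ then lie in one fiber of the hypersurface, and they are distinct by Lemma \ref{interp}(4). This is a contradiction.

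For kind (III), take $W_x$ in $G \times B \times Y$ and extend scalars to an uncountable algebraically closed field. The $G$-translates of $W_x$ are forward invariant, and they cover $G \times O$ for a dense open $O \subset B \times Y$. By Fact \ref{uncountable} there is a dense orbit. It meets $G \times O$, so one of its tails lies in a translate of $W_x$. Hence $W_x$ is the whole variety.
\end{proof}

\subsection{Fiber powers and weight}

For the remaining kinds, infinitely many invariant subvarieties may dominate the base. We avoid describing them by using the finiteness of weight, in the following form.

\begin{lemma}\label{weight}
Let $X \to B$ be a smooth fibration of systems, let $(Y',g')$ be a system, and let $n > \dim Y'$. Let $x_1, \dots, x_n \in X(k)$ be interpolable points above $b$, such that $(x_1, \dots, x_n)$ has a dense orbit in $X^{(n)}$. If $(b,y')$ has a dense orbit in $B \times Y'$, then some $(x_i,y')$ has a dense orbit in $X \times Y'$.
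\end{lemma}

\begin{proof}
The orbit closure of $(x_1, \dots, x_n, y')$ has a component $W$ that dominates $B \times Y'$ and is visited at infinitely many times. By Lemma \ref{interp}(1), it also dominates $X^{(n)}$. Let $(a_1, \dots, a_n, \eta)$ be its generic point, lying above $\beta \in B$. The $a_i$ are generic, and independent over $k(\beta)$ in the sense of transcendence degree.

Suppose that $a_i$ depends on $\eta$ over $k(\beta)$. Since $a_i$ is independent of the earlier $a_j$, it also depends on $\eta$ over $k(\beta, a_1, \dots, a_{i-1})$. By symmetry, adjoining $a_i$ to this field lowers the transcendence degree of $\eta$. This can happen for at most $\dim Y'$ indices. For any other index, $(a_i,\eta)$ is generic in $X \times Y'$, so $(x_i,y')$ has a dense orbit.
\end{proof}

Over a dense open subset of $X$, the map $f : X^\circ \to X$ is finite \'etale of degree $\deg f$. We call the points of the associated Hilbert subset \emph{full}.

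\begin{lemma}\label{full}
If $x \in X(k)$ is full and interpolable, with orbit closure $Z$, then $\deg (f|_Z) \geq \deg f$.
\end{lemma}

\begin{proof}
By Lemma \ref{interp}, the point $\Phi_x(-1)$ lies in $Z \cap X^\circ$ and is a preimage of $x$. The variety $Z$ is defined over $K(x)$, as every point of the orbit is. Since $x$ is full, $Z$ contains all $\deg f$ preimages of $x$ in $X^\circ$.

Next, $Z$ is smooth at $x$. Indeed, some $f^n(x)$ is a smooth point of $Z$, and the differential of $f^n$ embeds $T_xZ$ into $T_{f^n(x)}Z$.

Finally, $f : Z \cap X^\circ \to Z$ is a dominant quasi-finite morphism of irreducible varieties. Its fiber over the normal point $x$ therefore has at most $\deg(f|_Z)$ points.
\end{proof}

\begin{proposition}\label{stepIV}
Let $\pi : X \to B$ be a step of kind (IV). If $B$ is good, then so is $X$.
\end{proposition}

\begin{proof}
Fix $U$, $H$ and $n > \dim Y$. Each $X^{(j)}$ is smooth, and its self-map is \'etale on the fiber power of $X^\circ$. By Fact \ref{hyp} and Lemma \ref{hilbert}(1), there is a Hilbert subset of $X^{(n)}$ whose points $(x_1, \dots, x_n)$ satisfy, for each $j$:
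\begin{itemize}
\item $x_j \in H$,
\item $(x_1, \dots, x_j)$ is full, and lies on no totally invariant hypersurface of $X^{(j)}$.
\end{itemize}
By Lemma \ref{hilbert}(2), (3) and the goodness of $B$, we find such a point with all $x_j \in U$, lying above some $b$ for which $(b,y)$ has a dense orbit.

Let $Z_j$ be the orbit closure of the interpolable point $(x_1, \dots, x_j)$. We show that $Z_j = X^{(j)}$ by induction, starting from $Z_0 = B$. By induction $Z_j$ dominates $X^{(j-1)}$. By Lemma \ref{full}, its degree as a system is at least that of $X^{(j)}$, which exceeds that of $X^{(j-1)}$. So $Z_j \to X^{(j-1)}$ is not generically finite, and $Z_j$ has codimension at most one. If it were a hypersurface, it would be totally invariant by Lemma \ref{total}, contrary to our choice.

Thus $Z_n = X^{(n)}$, and Lemma \ref{weight} shows that some $(x_i,y)$ has a dense orbit.
\end{proof}

\section{Disintegration for birational surface maps}\label{sec:disint}

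In this section, $S$ is a smooth projective surface with an ample class $D$, and $f \in \Bir(S)$ has $\lambda = \lambda_1(f) > 1$. We say that $f$ is \emph{Kummer} if there is a generically finite map of systems $(A,\varphi) \dashrightarrow (S,f)$, where $A$ is $\Gm^2$ or an abelian surface and $\varphi$ is an automorphism of the variety $A$. We fix an embedding $k \subset \mathbb{C}$.

Our first lemma will show that the generic type of the system is minimal.

\begin{lemma}\label{curves}
Let $k_1 \supset k$ be algebraically closed, and let $C \subset S_{k_1}$ be an irreducible curve not defined over $k$. Then the strict transforms $f^n(C)$, for $n \in \mathbb{Z}$, are curves not defined over $k$, and their degrees are unbounded.
\end{lemma}

\begin{proof}
The first claim holds because each $f^n$, and every curve it contracts, is defined over $k$. Fix $n$, and work on a smooth model over $k$, dominating $S$, on which $f^n$ and $f^{-n}$ are morphisms to $S$. Put $L = (f^n)^*D + (f^{-n})^*D$. The strict transform of $C$ is nef, since a curve of negative self-intersection is rigid and hence defined over $k$.

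The Hodge index theorem, applied to the projections of the nef classes $D$ and $C$ to $L^\perp$, gives $(L^2)(D \cdot C) \leq 2(L \cdot D)(L \cdot C)$. Therefore
\[ D \cdot f^n(C) + D \cdot f^{-n}(C) = L \cdot C \geq \frac{\deg_D f^{2n}}{2 \deg_D f^n}\,(D \cdot C). \]
The right side tends to infinity by Fact \ref{surf}(1).
\end{proof}

Call a finite Galois extension of $k(S)$ \emph{stable} if $f^*$ extends to an automorphism of it. Equivalently, it is preserved by some (any) extension of $f^*$ to $k(S)^{\alg}$.

\begin{lemma}\label{core}
If $f$ is not Kummer, then $k(S)$ has a largest stable extension.
\end{lemma}

\begin{proof}
A compositum of stable extensions is stable, so it suffices to bound their degrees. Suppose that there are stable extensions $k(S_i)$ with Galois groups $\Delta_i$ and $|\Delta_i| \to \infty$. A lift $f_i \in \Bir(S_i)$ of $f$ normalizes $\Delta_i$, and has $\lambda_1(f_i) = \lambda$. No $S_i$ is birational to an abelian surface, and finite groups acting on K3 or Enriques surfaces have bounded order. By Fact \ref{surf}(2) and (3), we may thus assume that $S_i = \mathbb{P}^2$ and that the $f_i$ form a bounded set.

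The distance $r_i$ from $o$ to the axis of $f_i$ satisfies
\[ \cosh \operatorname{dist}(o, f_io) \geq 1 + (\cosh \log \lambda - 1) \cosh^2 r_i, \]
so the $r_i$ are bounded. The finite group $\Delta_i$ commutes with a power of $f_i$. It therefore fixes both ends of the axis and, being finite, fixes the axis pointwise. Its elements move $o$ by at most $2r_i$, so $\bigcup \Delta_i$ is bounded.

Take an ultraproduct over a nonprincipal ultrafilter on $\mathbb{N}$. The ultrapower of $k$ is isomorphic to $\mathbb{C}$. By boundedness, we obtain a Cremona transformation $f_\infty$ over this field, normalizing an infinite bounded subgroup. Since $\deg_D f_i^n \geq \lambda^n$ for all $i$ and $n$, we have $\lambda_1(f_\infty) \geq \lambda$. By Fact \ref{surf}(4), $f_\infty$ is conjugate to an automorphism of $\Gm^2$.

Once the exponent matrix of this automorphism and the degree of the conjugating map are fixed, this is a first order property. By \L{}o\'s's theorem it holds for some $f_i$, so $f$ is Kummer, a contradiction.
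\end{proof}

When $f$ is not Kummer, let $\rho : \tilde S \dashrightarrow S$ be a smooth projective model of the largest stable extension. Let $\Delta$ be its Galois group, and let $\tilde f$ be a lift of $f$. Define the group
\[ \Gamma = \{ h \in \Bir(\tilde S_{\mathbb{C}}) : \{\tilde f^n h \tilde f^{-n} : n \in \mathbb{Z}\} \text{ is bounded} \}. \]
The following is essentially known; compare \cite{BC} and \cite{Ur}.

\begin{lemma}\label{cyclic}
The index $\nu = [\Gamma : \langle \tilde f \rangle]$ is finite, and every element of $\Gamma$ is defined over $k$.
\end{lemma}

\begin{proof}
An element of $\Gamma$ moves the points $\tilde f^n o$ by a bounded distance, so it fixes both ends of the axis of $\tilde f$. Thus $\Gamma$ acts on the axis by translations. These form a discrete group by Fact \ref{surf}(3).

The kernel of the action is bounded and normalized by $\tilde f$. In the K3 and Enriques cases it is therefore finite. If $\tilde S$ is rational and the kernel is infinite, then $\tilde f$ is conjugate to an automorphism of $\Gm^2$ over $\mathbb{C}$, hence over $k$ by the Nullstellensatz. This is excluded. So the kernel is finite, and $\nu < \infty$.

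In particular $\Gamma$ is countable. It is stable under $\Aut(\mathbb{C}/k)$, and a map not defined over $k$ has uncountably many conjugates.
\end{proof}

We can now prove that all relations are binary, and that each coordinate takes part in boundedly many, up to powers of $f$.

\begin{theorem}\label{disint}
Suppose that $f$ is not Kummer. Let $Z \subset S^s$ be an irreducible subvariety that dominates each factor and is mapped dominantly to itself by $f \times \cdots \times f$. Let $(a_1, \dots, a_s)$ be its generic point, and choose $w_i \in \tilde S(k(Z)^{\alg})$ above $a_i$.
\begin{enumerate}
\item If $j \notin I$ and $a_j$ is not generic over $k(a_i : i \in I)$, then $w_j = h(w_i)$ for some $i \in I$ and $h \in \Gamma$.
\item If $a_j \neq f^r(a_i)$ for all $i \neq j$ and $r \in \mathbb{Z}$, then $Z$ dominates $S^I$ for some set $I$ of at least $s/\nu$ coordinates.
\end{enumerate}
\end{theorem}

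\begin{proof}
The self-map of $Z$ is birational, so there is a $k$-automorphism $\tau$ of $k(Z)^{\alg}$ with $\tau(a_i) = f(a_i)$ for all $i$. Let $k_1 \supset k$ be an algebraically closed subfield with $\tau(k_1) = k_1$, and let $(a,w)$ be one of the pairs $(a_i,w_i)$.

\smallskip
\emph{Claim 1. The point $a$ is either rational or generic over $k_1$.}

Otherwise its locus over $k_1$ is a curve $C$, not defined over $k$. Then $f^n(C) = C^{\tau^n}$ has constant degree, contradicting Lemma \ref{curves}.

\smallskip
\emph{Claim 2. If $a$ is generic over $k_1$, then $k_1(w)$ is the largest finite extension $L$ of $k_1(a)$ with $\tau(L) = L$.}

Both $\tau(w)$ and $\tilde f(w)$ lie above $f(a)$, so $\tau(w) = \gamma \tilde f(w)$ for some $\gamma \in \Delta$. Hence $\tau$ preserves $k_1(w)$.

Conversely, let $L$ be as in the claim. Passing to its Galois closure, we may assume that it is Galois. Suppose that $L$ ramifies along a curve $C \subset S_{k_1}$ not defined over $k$. The automorphism $\tau^n$ of $k_1(a)$ carries the valuation of $C$ to that of $(f^{-n}(C))^{\tau^n}$. So $L$ ramifies along this curve for every $n \in \mathbb{Z}$. There are finitely many branch curves, so the degrees of the $f^{-n}(C)$ are bounded, again contradicting Lemma \ref{curves}.

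By purity of the branch locus, $L$ is \'etale over an open subset of $S$ defined over $k$. In characteristic zero, the \'etale fundamental group is unchanged by an extension of algebraically closed fields \cite[XIII, 4.6]{SGA}. So $L = k_1E$ for a finite Galois extension $E$ of $k(a)$. As $k_1$ and $k(a)^{\alg}$ are linearly disjoint over $k$, we have $E = L \cap k(a)^{\alg}$. Thus $\tau(E) = E$, so $E$ is stable and $E \subset k(w)$. This proves the claim.

\smallskip
For (1), we may assume $I = \{1, \dots, l\}$. Let $i$ be least such that $a_j$ is not generic over $k(a_1, \dots, a_i)$, and put $k_1 = k(a_1, \dots, a_{i-1})^{\alg}$. Then $a_j$ is generic over $k_1$, and it is algebraic over $k_1(a_i)$ by Claim 1. So $a_i$ is also generic over $k_1$, and $k_1(a_i,a_j)$ is a finite $\tau$-invariant extension of both $k_1(a_i)$ and $k_1(a_j)$. Claim 2 now gives $k_1(w_i) = k_1(w_j)$. In other words, $w_j = h(w_i)$ for some $h \in \Bir(\tilde S_{k_1})$.

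Since $\Delta$ is finite and normalized by $\tilde f$, there is $m \geq 1$ with $(\gamma \tilde f)^m = \tilde f^m$ for all $\gamma \in \Delta$. So $\tau^m$ acts as $\tilde f^m$ on both $w_i$ and $w_j$. Applying $\tau^{mn}$ to $w_j = h(w_i)$ gives
\[ \tilde f^{mn} h \tilde f^{-mn} = h^{\tau^{mn}} \qquad (n \in \mathbb{Z}). \]
The maps on the right form a bounded set. Conjugating by $\tilde f, \dots, \tilde f^{m-1}$ preserves boundedness. After embedding $k_1$ in $\mathbb{C}$ over $k$, we conclude that $h \in \Gamma$.

For (2), let $I$ be maximal such that $Z$ dominates $S^I$. By (1), each $w_j$ equals $h(w_i)$ for some $i \in I$ and $h \in \Gamma$, where we take $h = 1$ if $j \in I$. If two indices $j, j'$ give the same $i$ and the same coset $\langle \tilde f \rangle h$, then $a_{j'} = f^r(a_j)$ for some $r$. This forces $j = j'$, so $s \leq \nu |I|$.
\end{proof}

Kummer maps are not disintegrated, but the group structure is available instead. The next proof uses the Mordell--Lang theorem as in \cite{GSc}, together with a $p$-adic nowhere density argument in the spirit of \cite{MP} and \cite{X}.

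\begin{lemma}\label{kummer}
Let $A$ be $\Gm^2$ or an abelian surface, let $\varphi$ be an automorphism of the variety $A$ with $\lambda_1(\varphi) > 1$, and let $k \subset \Cp$. For each $n$, there is a dense open subset of $A^n(\Cp)$ all of whose $k$-points have dense orbit.
\end{lemma}

\begin{proof}
On the Lie algebra of $A_{\mathbb{C}}$, the linear part of $\varphi$ has one eigenvalue of modulus greater than one and one of modulus less than one. So $\varphi$ has a fixed point, which we take as the origin, and every $\varphi^m - 1$ is an isogeny. Put $G = A^n$, with $\varphi$ acting diagonally.

The orbit of $x \in G(k)$ lies in a finitely generated subgroup. The Zariski closure of a subset of such a group is a finite union of cosets of algebraic subgroups \cite{Lau,Fa}. So the limit set of $x$ has a component $\varphi^r(x) + G'$, with $G'$ an algebraic subgroup, preserved by some $\varphi^m$. Then $(\varphi^m - 1)\varphi^r(x) \in G'$. Hence, if the orbit is not dense, $x$ lies in a proper algebraic subgroup, and is killed by a nonzero endomorphism of $G$.

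Let $\log : G(\Cp) \to \Cp^{2n}$ be the $p$-adic logarithm, using one branch in all coordinates if $G$ is a torus. It is a local homeomorphism compatible with endomorphisms. Since $\operatorname{End}(G)$ is a finitely generated group, the entries of the differentials of all endomorphisms lie in one finite-dimensional $\mathbb{Q}_p$-subspace $V \subset \Cp$. So if the orbit of $x$ is not dense, then $\log x$ lies in
\[ \Sigma = \Big\{ v \in \Cp^{2n} : \sum \ell_i v_i = 0 \text{ for some nonzero } \ell \in V^{2n} \Big\}. \]
This set is closed, because $\ell$ can be scaled into a compact set not containing $0$.

It also has empty interior. To avoid $\Sigma$, it suffices to choose the $v_i$ successively outside the sets $\{ -\ell_i^{-1} \sum_{j<i} \ell_j v_j : \ell \in V^{i},\ \ell_i \neq 0\}$. These are countable unions of compact sets, so they are meager in $\Cp$. The complement of $\log^{-1}(\Sigma)$ is therefore as required.
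\end{proof}

\begin{proposition}\label{stepV}
Under Assumption \ref{setup}, let $X \to B$ be a step of kind (V), with surface $(S,f)$. If $B$ is good, then so is $X$.
\end{proposition}

\begin{proof}
Fix $U$ and $H$, and choose $b$ satisfying \eqref{choice}. Identify $U \cap X_b$ with an open set $U_S \subset S(\Cp)$, which consists of interpolable points for $f$. Let $H_S \subset U_S$ be the dense set of $k$-points corresponding to $H$. Fix $n > \dim B + \dim Y$. By Lemma \ref{weight}, applied to $S \to \text{point}$ and $Y' = B \times Y$, it suffices to find a point of $H_S^n$ with dense orbit in $S^n$.

Suppose first that $f$ is Kummer. Apply $A^n \dashrightarrow S^n$, on its \'etale locus, to the open set of Lemma \ref{kummer}. The image is a dense open subset of $S^n(\Cp)$, so it meets $H_S^n$. A point of the intersection is the image of a $k$-point of $A^n$ with dense orbit. Its orbit contains the image of every point of that orbit at which the map is defined, and so is dense.

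Now suppose that $f$ is not Kummer. By Lemma \ref{interp}, the orbit closure of a point of $H_S$ is a fixed point, an invariant curve, or $S$. There are finitely many invariant curves, by Lemma \ref{total} and Fact \ref{hyp}. So all points of $H_S$ outside a proper Zariski closed set have dense orbit.

Put $s = n\nu$, and choose such points $x_1, \dots, x_s$ successively, with $x_j \notin \Phi_{x_i}(\Zp)$ for $i < j$. This is possible because compact subsets of $S(\Cp)$ are nowhere dense. By Lemma \ref{interp}(3), if one of two points were an iterate of the other, each would lie in the set $\Phi(\Zp)$ of the other. So $x_j \neq f^r(x_i)$ for $i \neq j$ and $r \geq 0$.

The orbit closure $Z$ of $(x_1, \dots, x_s)$ is irreducible, dominates each factor, and is mapped dominantly to itself. A relation $a_j = f^r(a_i)$ with $r \geq 0$ at its generic point would specialize to $x_j = f^r(x_i)$. So Theorem \ref{disint}(2) applies, and some $n$ of the $x_i$ have a dense orbit in $S^n$.
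\end{proof}

\section{Dense orbits for admissible analyses}\label{sec:main}

We prove Theorem \ref{B} in a form that does not depend on the birational model.

\begin{theorem}\label{main}
Under the hypotheses of Theorem \ref{B}, for every dense Zariski open $V \subset X$ there is $x \in X(k)$ whose orbit stays in $V$ and such that $(x,y)$ has a dense orbit.
\end{theorem}

\begin{proof}
As $V$ is arbitrary, the statement is birationally invariant in $X$. It also follows from the same statement for $f^m$ and $g^m$, applied to the set of points whose first $m$ iterates are defined and lie in $V$. So we may use the analysis of Proposition \ref{refine}.

Shrinking $X_1, X_2, \dots$ in turn, we make the varieties and the steps smooth. We then choose the $X_i^\circ$ compatibly, with $X_r^\circ \subset V$. Apply Fact \ref{padic} to $X_r$, and make the corresponding replacements at every level and on $Y$. Choose a field of definition $K$. Assumption \ref{setup} now holds, and $X_r(\Cp)$ contains a nonempty open set of interpolable points.

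By Propositions \ref{dominates}, \ref{stepIV} and \ref{stepV}, every level is good. So there is an interpolable $x \in X_r(k)$ such that $(x,y)$ has a dense orbit. The orbit of $x$ stays in $X_r^\circ \subset V$.
\end{proof}

Theorem \ref{A} and the first three parts of the corollary follow at once. For the fourth, note that $\operatorname{Hilb}^n(S)$ is birational to the quotient of $S^n$ by the symmetric group. An invariant function on $S^n$ gives one on the quotient, by taking symmetric functions of its translates. If there is none, apply Theorem \ref{main} to $S^n$, choosing $V$ so that it maps into the domain of definition of the induced map on $\operatorname{Hilb}^n(S)$.

\begin{example}
Let $f$ be an automorphism of positive entropy of a K3 surface $S$ over $\Qbar$. The proof of Proposition \ref{stepV} shows that every $S^n$ has an algebraic point with dense orbit. The same therefore holds for the induced automorphism of the hyperk\"ahler variety $\operatorname{Hilb}^n(S)$. By Lemma \ref{weight}, any algebraic point $y$ with dense orbit, in any system $Y$ over $\Qbar$, extends to an algebraic point with dense orbit in $S^n \times Y$.
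\end{example}

\end{document}
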